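\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\e}{\mathfrak e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathrm d}
\numberwithin{equation}{section}

\title{A mobility gap at zero in the spectrum of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be the adjacency operator of the Poisson--Galton--Watson tree with mean offspring $c$, the local limit of the Erd\H{o}s--R\'enyi graph. Coste and Salez proved that its density of states at zero switches on at $c=e$. We study the spectral type of $A$ near zero for $1<c<e$, and find a transition strictly inside this range. It is governed by the growth rate $\Lambda(c)$ of the $\ell^1$ mass of the projection onto $\ker A$. If $\Lambda(c)<1$, which holds for every $c\le1.8$, a whole neighbourhood of zero carries no absolutely continuous spectrum. The criterion is sharp: if $\Lambda(c)>1$, which holds for all $c$ close to $e$, then zero is a density point of the absolutely continuous spectrum.
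\end{abstract}

\tableofcontents

\section{Introduction}

We ask whether the Poisson--Galton--Watson tree has absolutely continuous spectrum at small energies. We first recall what is known at the level of the density of states.

\subsection{The Bauer--Golinelli transition}

The eigenvalue distribution of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$ converges to a deterministic measure $\mu_c$. Bauer and Golinelli \cite{BG} predicted that extended states appear at zero when $c$ crosses $e$. Coste and Salez \cite{CS} proved this in the following form. For $c<e$,
\begin{equation}\label{cs}
\mu_c\big([-\varepsilon,\varepsilon]\setminus\{0\}\big)=o(\varepsilon^2)\qquad(\varepsilon\to0),
\end{equation}
while for $c>e$ the left-hand side is not $o(\varepsilon)$.

This result counts the states near zero. Whether they conduct is a question about the spectral type of the limiting operator, which the averaged measure $\mu_c$ does not record.

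\begin{question}
For which $c$ is zero surrounded by a \emph{mobility gap}, that is, by an open interval free of absolutely continuous spectrum?
\end{question}

In view of \eqref{cs}, the natural guess is that the gap exists exactly for $c<e$. We show that a gap does exist far into the supercritical phase, that it closes before $e$, and that an explicit criterion on the kernel decides between the two cases.

\subsection{General framework}

\paragraph{Spectral measures.}
Let $(T,o)$ be a Galton--Watson tree with Poisson$(c)$ offspring. Throughout the paper, $1<c<e$. The adjacency operator $A$ of $T$ is almost surely essentially self-adjoint on finitely supported vectors \cite{BLS}. We write $(\e_v)$ for the canonical basis, $|v|$ for the depth of $v$, and $\mu_{(T,o)}$ for the spectral measure of $\e_o$. Then $\mu_c=\EE\,\mu_{(T,o)}$. When $T$ is infinite, the spectrum of $A$ is almost surely all of $\R$.

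\paragraph{Kernel vectors.}
Let $\Pi$ be the orthogonal projection onto $\ker A$, and put $\alpha_o=\langle\e_o,\Pi\e_o\rangle$. On the event $\{\alpha_o>0\}$, the vector $\psi=\Pi\e_o/\alpha_o$ has the least $\ell^2$ norm among kernel vectors with $\psi(o)=1$. Define
\begin{equation}\label{Lambda}
\chi_n=\EE\Big[\sum_{|v|=2n}|\psi(v)|\ \Big|\ \alpha_o>0\Big],\qquad \Lambda(c)=\lim_{n\to\infty}\chi_n^{1/n}.
\end{equation}
We shall see that $\psi$ vanishes at odd depths and that $(\chi_n)$ is submultiplicative. Thus $\Lambda(c)=\inf_n\chi_n^{1/n}$, and $\Lambda(c)<1$ if and only if $\EE[\|\psi\|_1\mid\alpha_o>0]<\infty$.

\paragraph{State of the art.}
The measure $\mu_c$ has a continuous part for every $c>1$ \cite{BSV}. Absolutely continuous spectrum for the operator is known for trees close to a regular one \cite{Kel,Bor}, and for Poisson trees with large $c$ by Arras and Bordenave \cite{AB}. The latter mention both $e$ and the physicists' value $1.42$ as candidates for its onset. In the opposite direction, Becker and Oltman \cite{BO} recently excluded absolutely continuous spectrum for bond percolation on regular trees, in a small window above the percolation threshold.

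For the Anderson model on a regular tree, Aizenman and Warzel \cite{AW} showed that the relevant criterion is $\ell^1$ summability of the Green function. This goes back to \cite{ATA}, and it leads to mobility edges at large degree \cite{AL}. These works rely on a potential with a bounded density. In our setting all the randomness is discrete, and dangling finite trees create resonances at a dense set of energies.

\subsection{Results}

Our main result produces a mobility gap without any smallness assumption on $c-1$.

\begin{theorem}[Mobility gap]\label{th:gap}
If $\Lambda(c)<1$, there is $E_0=E_0(c)>0$ such that, almost surely, $A$ has no absolutely continuous spectrum in $(-E_0,E_0)$.
\end{theorem}

The second result shows that the criterion cannot be improved.

\begin{theorem}[Sharpness]\label{th:sharp}
If $\Lambda(c)>1$, there is a deterministic Borel set $\mathcal S\subset\R$ with Lebesgue density $1$ at zero and the following property. Almost surely on $\{T\text{ is infinite}\}$, the absolutely continuous part of $\mu_{(T,o)}$ has positive density at almost every point of $\mathcal S$.
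\end{theorem}

Both cases occur. Let $q$ be the solution of $q=e^{-cq}$.

\begin{theorem}[Location of the transition]\label{th:loc}
We have $\Lambda(c)\le c(1-q)$. In particular, $\Lambda(c)<1$ for all $c\le1.8$. On the other hand, $\Lambda(c)>1$ for all $c<e$ sufficiently close to $e$.
\end{theorem}

So there are two distinct transitions at the band centre. The mobility gap closes somewhere in $(1.8,e)$, and the density of states at zero switches on only at $e$. Just below $e$, the states near zero are rare by \eqref{cs}, and some of them are nevertheless extended.

We leave three points open. The case $\Lambda(c)=1$ is not covered. We expect that $\Lambda$ crosses $1$ only once, but do not prove it. Finally, we do not show that the singular spectrum in the gap is pure point.

To prove Theorem \ref{th:gap}, we bound the $L^2$ spectral radius of a random M\"obius map. Such averages were used in \cite{SVW,BO}. Here the bound has to hold up to the exact threshold and at every small energy, and we obtain it by separating frequencies. Low frequencies are controlled by $\Lambda(c)$. High frequencies are destroyed by branching, except on finite subtrees, whose total weight is subcritical. We do this for an explicit approximation of the Green function, and then show that the true Green function stays close to it.

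\section{Main ingredients}

The letters $C,C'$ denote positive constants depending only on $c$, unless stated otherwise.

\subsection{Local recursion}

For $\im z>0$, let $\Gamma_v(z)$ be the diagonal resolvent entry at $v$ of the subtree of descendants of $v$. Writing $\partial v$ for the set of children of $v$, we have
\begin{equation}\label{rec}
\Gamma_v(z)=-\Big(z+\sum_{u\in\partial v}\Gamma_u(z)\Big)^{-1}.
\end{equation}
Call $E\in\R$ \emph{typical} if, almost surely, all limits $\Gamma_v=\Gamma_v(E+i0)$ exist and are finite and non-zero, and if $\EE|\Gamma_o|^{1/2}<\infty$. By the weak-type $(1,1)$ inequality for Cauchy transforms and Fubini's theorem, almost every $E$ is typical. The absolutely continuous part of $\mu_{(T,o)}$ has density $\pi^{-1}\im\Gamma_o(E+i0)$.

Let $o=v_0,\dots,v_n=v$ be the ancestors of a vertex $v$ at depth $n$. The \emph{side children} of $v_j$ are its children other than $v_{j+1}$ (all its children if $j=n$). We use the \emph{many-to-one formula}: summing a function of the $n+1$ families of side subtrees over $|v|=n$ and taking expectations gives $c^n$ times its mean for $n+1$ independent Poisson$(c)$ families of independent copies of $T$.

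For $\im\zeta>0$, let $\omega_\zeta$ be the Cauchy law with centre $\operatorname{Re}\zeta$ and scale $\im\zeta$. For real $\zeta$, put $\omega_\zeta=\delta_\zeta$. As in Lloyd's model \cite{Llo}, we use three facts: $\omega_\zeta*\omega_{\zeta'}=\omega_{\zeta+\zeta'}$; the map $x\mapsto-1/x$ sends $\omega_\zeta$ to $\omega_{-1/\zeta}$; and
\begin{equation}\label{cauchy}
\int\frac{\omega_\zeta(\dd x)}{x+\zeta'}=\frac1{\zeta+\zeta'}\qquad(\im\zeta'>0).
\end{equation}

\subsection{The kernel}

Let $\alpha_v$ be the mass at zero of the spectral measure with Stieltjes transform $\Gamma_v$, and let $\beta_v$ be the integral of $\lambda^{-2}$ against this measure. We recall the following from \cite{BLS,CS}. Since $c<e$, almost surely each vertex has either \emph{type $+$} ($\alpha_v>0$) or \emph{type $-$} ($\beta_v<\infty$). A vertex has type $+$ if and only if it has no child of type $+$, and this has probability $q$. With $\partial^\pm v$ denoting the children of each type,
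\begin{equation}\label{ab}
\alpha_v=\Big(1+\sum_{u\in\partial^-v}\beta_u\Big)^{-1}\quad(\text{type }+),\qquad
\beta_v=\Big(\sum_{u\in\partial^+v}\alpha_u\Big)^{-1}\quad(\text{type }-).
\end{equation}
We put $w=cq$, so that $w<1$ and $e^{-w}=q$. The number $q$ is the only solution of $x=\exp(-ce^{-cx})$, and $\mu_c(\{0\})=(2+w)q-1$.

Let $s=\sum_{u\in\partial^+o}\alpha_u$ and $r=1+\sum_{u\in\partial^-o}\beta_u$. These variables are independent, and $1/r$ has the law of $\alpha_o$ given type $+$. Let $(s_j,r_j)$ be independent copies of $(s,r)$. Define continuants by $K(\emptyset)=1$, $K(x_1)=x_1$ and $K(x_1,\dots,x_m)=x_1K(x_2,\dots,x_m)+K(x_3,\dots,x_m)$. Then $Y_n=K(s_1,r_1,\dots,s_n,r_n)\ge1$ is the bottom-right entry of
\begin{equation}\label{Mn}
M_n=\prod_{j=1}^n\begin{pmatrix}1&r_j\\ s_j&1+s_jr_j\end{pmatrix}.
\end{equation}

We have $|\langle\e_v,(A-it)^{-1}\e_o\rangle|=\prod_j|\Gamma_{v_j}(it)|$. As $t\to0$, a factor of type $+$ behaves like $\alpha/t$, and a factor of type $-$ like $\beta t$. Hence $\psi(v)=0$ unless the types along the path read $+,-,+,\dots,+$. In that case $|\psi(v)|=\prod_{j=1}^n\beta_{v_{2j-1}}\alpha_{v_{2j}}$, where $|v|=2n$. The path alternates exactly when its even vertices have no side child of type $+$. The many-to-one formula therefore gives
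\begin{equation}\label{chi}
\chi_n=(c^2q)^n\,\EE[1/Y_n].
\end{equation}
The matrices in \eqref{Mn} are non-negative, so $\chi_{n+m}\le\chi_n\chi_m$.

The next lemma measures the size of the Karp--Sipser \cite{KS} certificate of a type. Let $(R,B)$ be the minimal non-negative solution of
\[
R_v=1+\sum_{u\in\partial^-v}B_u\quad(\text{type }+),\qquad
B_v=1+|\partial^-v|+\min_{u\in\partial^+v}R_u\quad(\text{type }-).
\]

\begin{lem}[Small certificates]\label{lm:cert}
Given its type, $R_o$ or $B_o$ has a finite exponential moment. Moreover $1/\alpha_o\le R_o$ on type $+$.
\end{lem}

\begin{proof}
No vertex is \emph{certified} at stage $0$. A vertex is certified at stage $k+1$ if each of its children has a child certified at stage $k$. By induction, certified vertices have type $+$ and finite $R$. Their probabilities satisfy $p_{k+1}=\exp(-ce^{-cp_k})$, so they increase to $q$. Hence $R$ and $B$ are almost surely finite.

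Keep all children of each $+$ vertex and one minimizing child of each $-$ vertex. This selects a finite subtree with at most $R_o$ vertices of type $+$. Putting the signs $(-1)^{|v|/2}$ on these vertices gives a kernel vector. Thus $1/\alpha_o=\|\psi\|_2^2\le R_o$.

In the rest of the proof, laws are conditional on the relevant type. Fix $h<\infty$, and let $B^h=\min(B,h)$ and $R^h_v=1+\sum_uB_u^h$. Then $B_v^h\le1+|\partial^-v|+\min_uR_u^h$. With $G(x)=\PP(R^h>x)$,
\[
\PP\big(\min_uR^h_u>x\big)=\frac{e^{wG(x)}-1}{e^w-1}\le\frac{\sqrt w\,q}{1-q}\,G(x)\qquad(x\ge x_0),
\]
where $x_0$ does not depend on $h$, because $R^h\le R<\infty$. So $m(\theta)=\EE e^{\theta B^h}-1$ satisfies
\[
1+m\le\EE e^{\theta(1+|\partial^-o|)}\Big(e^{\theta x_0}+\frac{\sqrt w\,q}{1-q}\big(e^{\theta+c(1-q)m}-1\big)\Big).
\]
At $\theta=0$ the right-hand side is $1+w^{3/2}m+O(m^2)$. The inequality therefore fails at some small $m=m_0>0$ for all $\theta\le\theta_0$, with $m_0,\theta_0$ independent of $h$. Since $m(\cdot)$ is continuous and $m(0)=0$, we get $m(\theta_0)<m_0$. Let $h\to\infty$. The claim for $R$ follows from the one for $B$.
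\end{proof}

\subsection{Averages of M\"obius maps}

The group $\mathrm{SL}_2(\R)$ acts on $\R\cup\{\infty\}$, and on $L^2(\R)$ by the positivity-preserving unitaries $U_gf=\sqrt{g'}\,f\circ g$. Note that $U_gU_h=U_{hg}$. Put
\[
g_S=\begin{pmatrix}0&-1\\1&S\end{pmatrix},\qquad g_Sx=-\frac1{x+S},\qquad\|g_S\|\le1+|S|.
\]
For a law $p$ on $\R$, let $\cT_p=\int U_{g_S}\,p(\dd S)$.

The substitution $x=\tan\phi$ identifies $\R\cup\{\infty\}$ with the circle $\R/\pi\mathbb Z$, whose distance we denote by $d$. We have $d(g_Sx,g_Sx')\le|x-x'|$ for every $S$. On the circle, $U_g$ is given by the same formula, now with $g'(\phi)=|g(\sin\phi,\cos\phi)|^{-2}$. In particular $\|g\|^{-2}\le g'\le\|g\|^2$ there.

\begin{lem}[Criterion]\label{lm:crit}
Let $E$ be typical. Let $p$ be the law of $E+X_1+\dots+X_N$, where $N$ is Poisson$(c)$ and the $X_i$ are independent with law $\EE\,\omega_{\Gamma_o}$. If $\|(c\cT_p)^n\|<1$ for some $n$, then $\Gamma_o$ is almost surely real.
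\end{lem}

\begin{proof}
Let $f(x)=\EE\big[\sqrt{\im\Gamma_o}\,/|1-x\Gamma_o|\big]$. On $\{\im\Gamma_o>0\}$, the integrand has $L^2(\dd x)$ norm $\sqrt\pi$, so $f\in L^2(\R)$. By \eqref{rec},
\[
\frac{\sqrt{\im\Gamma_o}}{|1-x\Gamma_o|}\le\sum_{u\in\partial o}\frac{\sqrt{\im\Gamma_u}}{|x+\Gamma_u+\Sigma_u|},\qquad\Sigma_u=E+\sum_{u'\in\partial o\setminus\{u\}}\Gamma_{u'}.
\]
By \eqref{cauchy}, each term can only increase if we replace $\Sigma_u$ by $S\sim\omega_{\Sigma_u}$ and average. Under the many-to-one formula, $S$ has law $p$ and is independent of $\Gamma_u$. Since $|x+\Gamma_u+S|=|x+S|\,|1-(g_Sx)\Gamma_u|$, we obtain $f\le c\cT_pf$. Iterating gives $f=0$.
\end{proof}

The next lemma is a quantitative form of the weak continuity of convolution norms on $\mathrm{SL}_2(\R)$; compare \cite{Sha}.

\begin{lem}[Perturbation]\label{lm:pert}
Let $H$ be large, and let $W,W_*$ be random elements of $\mathrm{SL}_2(\R)$. Suppose that $\|W\|\le H$ and $\|W-W_*\|\le H^{-10}$ outside an event of probability $\delta$. Then $\|\EE U_{W_*}\|\le9\|\EE U_W\|+\delta$.
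\end{lem}

\begin{proof}
Work on the circle, with non-negative unit vectors $f_1,f_2$. Let $F_i(x,\rho)^2$ be the average of $f_i^2$ over $[x-\rho,x+\rho]$. Let $\bar f_i(x)^2$ be the average of $F_i(x,\rho)^2$ for $\log\rho$ uniform on $[-8\log H,-2\log H]$. Each $\bar f_i$ is a unit vector.

Suppose that $\|g\|\le H$, $\|g-g_*\|\le H^{-10}$ and $H^{-6}\le\rho\le H^{-5}$. Then $g$ and $g_*$ differ by $O(H^{-9})$ on the circle, and $g'$ varies by a factor $1+O(H^{-3})$ on $[x-\rho,x+\rho]$. So $g_*$ maps this arc into the arc of radius $2\rho g'(x)$ around $gx$. Apply Cauchy--Schwarz on each such arc and integrate in $x$:
\[
\langle f_1,U_{g_*}f_2\rangle\le\int F_1(x,\rho)\sqrt{2g'(x)}\,F_2\big(gx,2\rho g'(x)\big)\,\dd x.
\]
Now average over $\log\rho$ and apply Cauchy--Schwarz in this variable. Both radii stay in $[H^{-8},H^{-2}]$, so $\langle f_1,U_{g_*}f_2\rangle\le6\sqrt2\,\langle\bar f_1,U_g\bar f_2\rangle$. Taking expectations concludes the proof.
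\end{proof}

\begin{lem}[Contraction of distances]\label{lm:dist}
For every random $W\in\mathrm{SL}_2(\R)$, every $H\ge1$ and all $x,x'$,
\[
\EE\big[d(Wx,Wx');\|W\|\le H\big]\le C(1+\log H)\,\|\EE U_W\|.
\]
\end{lem}

\begin{proof}
Represent $x\ne x'$ by unit vectors $a,b$ with $D=\det(a,b)>0$. Then $\sin d(Wx,Wx')=D/(|Wa||Wb|)$. Let $h_t\in\mathrm{SL}_2(\R)$ have columns $e^ta/\sqrt D$ and $e^{-t}b/\sqrt D$. We have
\[
\|Wh_t\|^{-2}\ge\frac{D}{e^{2t}|Wa|^2+e^{-2t}|Wb|^2}.
\]
If $\|W\|\le H$, the right-hand side peaks at some $|t|\le\log H$. Hence
\[
d(Wx,Wx')\le C\int_{|t|\le1+\log H}\|Wh_t\|^{-2}\,\dd t.
\]
If $f$ is the constant unit vector on the circle, then $\|Wh_t\|^{-2}\le\|Wh_t\|^{-1}\le\langle f,U_{h_t}U_Wf\rangle$. The expectation of the last quantity is at most $\|\EE U_W\|$.
\end{proof}

\section{The Poisson--Galton--Watson tree near zero energy}

\subsection{A reference solution}

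Until the end of Section \ref{sec:gap} we assume that $\Lambda(c)<1$ and that $E>0$ is small. Set
\[
L=\log(1/E),\qquad M=E^{-1/2}.
\]
A quantity is \emph{negligible} if it is $O(e^{-L^k})$ for every $k$ as $E\to0$.

We look for a solution of \eqref{rec} of the form
\[
\xi_v=-a_v/E\quad(\text{type }+),\qquad\xi_v=Eb_v\quad(\text{type }-).
\]
Imposing a cutoff on $b$ leads to the system
\begin{equation}\label{clip}
\frac1{a_v}=1+\sum_{u\in\partial^-v}b_u,\qquad
\frac1{b_v}=\max\Big\{\frac1M,\ \sum_{u\in\partial^+v}a_u-E^2\Big(1+\sum_{u\in\partial^-v}b_u\Big)\Big\}.
\end{equation}
After eliminating $a$, this is a continuous and increasing recursion for $b$. Iterating it from $b=0$ defines a solution, and $\xi_v$ is a function of the subtree at $v$. We always have $|\xi_v|\le1/E$.

Call $v$ \emph{tame} if $|\partial v|\le M$ and, for type $-$, if also $b_v<M$. At a tame vertex, $\xi$ satisfies \eqref{rec} with $z=E$, and
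\begin{equation}\label{tame}
E^2\le|\xi_v|\le E^{-1}.
\end{equation}

\begin{lem}[Reference solution]\label{lm:ref}
The probability that $o$ is not tame is negligible. As $E\to0$, we have $a_v\to\alpha_v$ and $b_v\to\beta_v$ almost surely.
\end{lem}

\begin{proof}
We check that the iteration preserves the bound $b\le\min(B,M)$. Let $v$ have type $-$ and $B_v\le M$. Put $n=|\partial^-v|$ and $R=\min_uR_u$. Then $\sum a_u\ge1/R$, and
\[
\frac1R-\frac1{B_v}\ge\frac{1+n}{M^2}\ge E^2(1+nM).
\]
So the new value of $b_v$ is at most $B_v$. The first claim now follows from Lemma \ref{lm:cert}.

Since $b\le B$, it remains to identify a pointwise limit point $(\alpha',\beta')$. It solves \eqref{ab}, with $1/\alpha'\le R$. On type $+$, subtracting the two recursions and iterating gives
\[
\frac1{\alpha_o}-\frac1{\alpha'_o}=\sum_{v}\prod_{j=1}^n\big(\beta_{v_{2j-1}}\alpha_{v_{2j}}\big)\big(\beta'_{v_{2j-1}}\alpha'_{v_{2j}}\big)\Big(\frac1{\alpha_v}-\frac1{\alpha'_v}\Big),
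\]
where the sum runs over alternating paths of length $2n$. Each factor $\beta'\alpha'$ is at most $1$, so the modulus is at most $\sum_{|v|=2n}|\psi(v)|R_v$. Since $Y_n\ge Y_{n-1}$, this bound has expectation at most $C\chi_{n-1}$, which is summable in $n$. Hence $\alpha'=\alpha$, and then $\beta'=\beta$.
\end{proof}

For any fixed $k$, it follows that all vertices of depth at most $L^k$ are tame, outside an event of negligible probability. By Cauchy--Schwarz, that event remains negligible when it is weighted by the number of such vertices.

Let $\tilde p$ be the law of $\tilde S=E+\sum_{u\in\partial o}\xi_u$. The event $|\tilde S|>E^{-2}$ has negligible probability.

Write $\Delta(S_1,\dots,S_n)$ for the determinant of the tridiagonal matrix with diagonal $S_1,\dots,S_n$ and off-diagonal entries $1$. Given $v$ at depth $n$, let $S_j$ be $E$ plus the sum of $\xi$ over the side children of $v_j$, and put
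\[
D_v=\Delta(S_0,\dots,S_n),\qquad D_v^-=\Delta(S_0,\dots,S_{n-1}).
\]
Say that $v$ has a \emph{tame path} if $v_0,\dots,v_n$ are tame. In that case,
\begin{equation}\label{det}
\xi_o=-\Delta(S_1,\dots,S_n)/D_v,\qquad|D_v|^{-1}=\prod_{j=0}^n|\xi_{v_j}|.
\end{equation}

\subsection{Low and high frequencies}

The hypothesis on $\Lambda(c)$ controls the sum over paths.

\begin{lem}[Path sums]\label{lm:path}
There is $\kappa<1$ such that, for all small $E$ and all $n$,
\[
\EE\sum_{|v|=n}|D_v|^{-1}\mathbf 1_{(v\text{ has a tame path})}\le CE^{-1}\kappa^n.
\]
\end{lem}

\begin{proof}
Pair each $+$ vertex of the path, other than the root, with its parent. An unpaired root of type $+$ contributes at most $1/E$ to the product in \eqref{det}. An unpaired $-$ vertex contributes at most $EM=\sqrt E$. The remaining vertices form runs of consecutive pairs.

Consider a run of $\ell$ pairs, with values $b_1,a_1,\dots,b_\ell,a_\ell$. Let $\tilde s_j$ be the sum of $a$ over the side children of type $+$ of the $j$-th $-$ vertex. Let $\tilde r_j$ be $1$ plus the sum of $b$ over the side children of the $j$-th $+$ vertex. By \eqref{clip} and tameness,
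\[
1\le b_j(a_j+\tilde s_j)\le1+2\sqrt E.
\]
Define $a^0_\ell=1/\tilde r_\ell$ and $1/a_j^0=\tilde r_j+1/(\tilde s_{j+1}+a_{j+1}^0)$. The lower bound above gives $a_j\le a_j^0$ by backward induction. The upper bound then gives
\[
\prod_{j=1}^\ell a_jb_j\le(1+2\sqrt E)^\ell\prod_{j=1}^\ell\frac{a_j^0}{a_j^0+\tilde s_j}=\frac{(1+2\sqrt E)^\ell}{K(\tilde s_1,\tilde r_1,\dots,\tilde s_\ell,\tilde r_\ell)}.
\]
In the many-to-one formula, we assign a factor $c$ to each vertex. A $+$ vertex also has no side child of type $+$, which has probability $q$. The run thus has weight at most $\tilde\chi_\ell$, defined as $(c^2q)^\ell$ times the mean of the last fraction.

The sequence $(\tilde\chi_\ell)$ is submultiplicative, and $\tilde\chi_\ell\to\chi_\ell$ as $E\to0$ by Lemma \ref{lm:ref}. Hence $\tilde\chi_\ell\le C\kappa_0^{2\ell}$ for some $\kappa_0<1$, uniformly for small $E$.

Fix $\kappa\in(\kappa_0,1)$ and let $C'=\sum_{\ell\ge0}C(\kappa_0/\kappa)^{2\ell}$. Multiply the weight of each sequence of types by $\kappa^{-1}$ per vertex, and sum according to the number $k$ of unpaired $-$ vertices. The total is at most $CE^{-1}\sum_k C'(cC'\sqrt E/\kappa)^k$, which is $O(E^{-1})$.
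\end{proof}

Let $q_\dagger$ be the extinction probability of $T$. Recall that $q_\dagger=e^{c(q_\dagger-1)}$ and $cq_\dagger<1$.

\begin{lem}[High frequencies]\label{lm:fourier}
Uniformly over $e^{L^3}\le|k|\le e^{L^7}$, we have $|\EE e^{ik\xi_o}|\le q_\dagger+o(1)$ as $E\to0$.
\end{lem}

\begin{proof}
We resample the number of leaves at many distant vertices, chosen so that each of them affects $\xi_o$ roughly at scale $1/|k|$.

\emph{Step 1: regular trees.} Let $J=\lceil L^8\rceil$. Call a tree \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(a)] All vertices of depth at most $J$ are tame.
\item[(b)] $E^2\le|D_v^-/D_v|\le E^{-1}$ whenever $|v|\le J$.
\item[(c)] $|D_v|\ge e^{L^7}$ whenever $|v|=J$.
\end{enumerate}
Condition (a) fails with negligible probability. In the many-to-one formula the $S_j$ are i.i.d., so we may reverse their order. This turns $D_v^-/D_v$ into the ratio in \eqref{det}. By \eqref{tame}, the expected number of vertices violating (b) is therefore negligible. Lemma \ref{lm:path} and Markov's inequality handle (c). So $T$ is regular with probability at least $1-e^{-L^7}$.

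\emph{Step 2: an exchangeable pair.} If $T$ is finite, put $T'=T$. Otherwise, choose an infinite ray $v_0,v_1,\dots$ by picking at each step a uniform child with infinitely many descendants. Choose $j$ uniformly in $\{0,\dots,J\}$. Let $T'$ be obtained by replacing the number of children of $v_j$ that are leaves by a fresh Poisson$(ce^{-c})$ variable. Given everything else, the original number has this same law. So $(T,T')$ is exchangeable.

Suppose that both trees are regular and that the number has changed. A leaf has $\xi=-1/E$, so $S_j$ changes by some $h$ with $E^{-1}\le|h|\le E^{-2}$, and the other $S_i$ are unchanged. By \eqref{det}, $|\xi_o-\xi_o'|=|h|/|D_{v_j}D'_{v_j}|$. Since $D^-_{v_j}$ is the same in both trees, (b) gives
\begin{equation}\label{switch}
E^2D_{v_j}^{-2}\le|\xi_o-\xi_o'|\le E^{-5}D_{v_j}^{-2}.
\end{equation}

\emph{Step 3: linearization.} Let $\ell=\lceil24L/\log c\rceil$, and condition on the first $\ell$ generations. Let $T_1,\dots,T_m$ be the subtrees rooted at depth $\ell$, and apply Step 2 independently to each of them. Write $X_i,X_i'$ for the two root values. Put $\tau=E^{-4\ell}/|k|$, and reset $X_i'=X_i$ if $|X_i-X_i'|>\tau$. The pairs remain exchangeable.

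With probability $1-o(1)$, all vertices of depth less than $\ell$ are tame and all $T_i,T_i'$ are regular. On this event $\xi_o=\Psi(X)$, where $\Psi$ is the rational function obtained by iterating \eqref{rec} with $z=E$. Moreover $\Psi_i:=\partial_i\Psi(X)$ is the product of $\xi_u^2$ over the strict ancestors $u$ of the root of $T_i$. So $\Psi_i\in[E^{4\ell},E^{-2\ell}]$.

By \eqref{tame}, a small complex perturbation of $X$ grows by a factor at most $2ME^{-2}$ per generation. So $\Psi$ is holomorphic on the polydisc of radius $E^{3\ell+2}$ around $X$, and stays within $1$ of $\Psi(X)$ there. On the polydisc of radius $\tau$, the first-order Taylor remainder is thus at most $e^{CL^2}k^{-2}=o(1/|k|)$.

By exchangeability, we may replace each $X_i$ by $X_i'$ according to an independent fair coin. Averaging over the coins gives
\begin{equation}\label{cos}
|\EE e^{ik\xi_o}|\le\EE\prod_{i=1}^m|\cos(\vartheta_i/2)|+o(1),\qquad\vartheta_i=|k|\Psi_i|X_i-X_i'|.
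\end{equation}

\emph{Step 4: counting.} Condition on $T$ and on the rays. For each infinite regular $T_i$, let $j_i$ be the first $j$ such that $|k|\Psi_iD_{v_j}^{-2}\le E^5$, where $D$ is computed in $T_i$. The lower bound on $|k|$ gives $j_i\ge1$. The upper bound and (c) give $j_i\le J$. By \eqref{tame} and \eqref{det}, the value of this quantity at $j_i$ is at least $E^9$.

With probability at least $1/(CJ)$, independently for different $i$, Step 2 picks $j=j_i$ and changes the number of leaves. If $T_i'$ is regular, then \eqref{switch} shows that no reset occurs and that $\vartheta_i\in[E^{11},1]$.

On survival, the Kesten--Stigum theorem shows that at least $E^{-23}$ of the $T_i$ are infinite, with probability $1-o(1)$. Since $E^{-23}/J\gg E^{-22}$, the product in \eqref{cos} tends to $0$ in probability on survival. On extinction we bound it by $1$.
\end{proof}

We now combine the two estimates. Set $n_0=\lceil L^4\rceil$ and $\delta=e^{-L^6}$. Call a law $p$ \emph{admissible} if $S\sim p$ can be coupled with $\tilde S\sim\tilde p$ so that $\PP(|S-\tilde S|>\delta)\le\delta$.

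\begin{prop}[Spectral radius]\label{pr:radius}
For small $E$ and all admissible laws $p_1,\dots,p_{n_0}$,
\[
c^{n_0}\|\cT_{p_1}\cdots\cT_{p_{n_0}}\|\le1/2.
\]
\end{prop}

\begin{proof}
Put $\delta_0=e^{-L^3}/L$ and $\delta_1=Le^{-L^7}$. We first treat the admissible law $p=\tilde p*\omega_{i\delta_1}$.

Write $\cT_p=P\cU$, where $\cU=U_{g_0}$ and $Pf(x)=\int f(x+S)\,p(\dd S)$. Let $\cC$ be convolution with $\omega_{i\delta_0}$, which commutes with translations. Split $c\cT_p=\cQ+\cR$, where $\cQ=c\,\cC P\cU$. By Plancherel's theorem,
\[
\|\cR\|=c\sup_k\big(1-e^{-\delta_0|k|}\big)\,e^{-\delta_1|k|}\exp\big(c(\operatorname{Re}\EE e^{ik\xi_o}-1)\big).
\]
The first factor is $o(1)$ for $|k|\le e^{L^3}$, and the second is $o(1)$ for $|k|\ge e^{L^7}$. In between, Lemma \ref{lm:fourier} applies. Hence $\|\cR\|\le cq_\dagger+o(1)$. After increasing $\kappa<1$, we may assume that $\|\cR\|\le\kappa$.

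Next, let $W\in\mathrm{SL}_2(\R)$ have lower-left entry $\gamma$, and put $t=\min(1,|\gamma|^{-1})$. We claim that
\begin{equation}\label{smooth}
\|\cC U_W\cC\|\le C\delta_0^{-1}\,t\log(e/t).
\end{equation}
This is trivial for $|\gamma|\le1$. Otherwise, up to translations on both sides, $U_Wf(x)=f(-1/(\gamma^2x))/|\gamma x|$. The images $h_1,h_2$ of two unit vectors under $\cC$ satisfy $\|h_i\|_2\le1$ and $\|h_i\|_\infty\le\delta_0^{-1/2}$. In $\langle h_1,U_Wh_2\rangle$, the region $|x|>1$ contributes at most $\sqrt2\,\delta_0^{-1/2}t$ by Cauchy--Schwarz. So does the region $|x|<\gamma^{-2}$, by symmetry. The remaining region contributes at most $4\delta_0^{-1}t\log(1/t)$. This proves \eqref{smooth}.

For $0\le b\le n_0$, we have
\[
\cQ(c\cT_p)^b\cQ=c^{b+2}P\,\big[\cC\,\EE U_W\,\cC\big]\,P\cU,\qquad W=g_{S_b}\cdots g_{S_1}g_0,
\]
where the $S_j$ are independent with law $p$. Here $\gamma=\Delta(S_1,\dots,S_b)$. Outside an event of probability at most $2n_0\delta$, removing the Cauchy noise from the $S_j$ changes $\gamma$ by at most $n_0\delta E^{-3n_0}\le1/2$, and so changes $t$ by at most a factor $2$. Lemma \ref{lm:path} and the many-to-one formula now give $c^b\EE t\le CE^{-1}\kappa^b$; paths that are not tame contribute a negligible amount. The function $t\log(e/t)$ is concave and increasing on $[0,1]$, so
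\[
\|\cQ(c\cT_p)^b\cQ\|\le Cn_0\delta_0^{-1}E^{-1}\kappa^b.
\]

Expand $(\cQ+\cR)^{n_0}$ according to the first and last occurrences of $\cQ$. Since $\|\cQ\|\le c$, we find
\[
\|(c\cT_p)^{n_0}\|\le Cn_0^3\delta_0^{-1}E^{-1}\kappa^{n_0}\le e^{-L^3}.
\]

For general admissible laws, couple each of them with $p$ through $\tilde p$, and apply Lemma \ref{lm:pert} with $H=E^{-3n_0}$. Outside an event of probability at most $3n_0\delta$, the product built from $p$ has norm at most $H$, and the two products differ by at most $2n_0\delta H\le H^{-10}$. The norm in the statement is therefore at most $9e^{-L^3}+3n_0c^{n_0}\delta\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:gap}}\label{sec:gap}

It remains to compare the true Green function with the reference solution. The comparison must hold at almost every small energy, including those very close to an eigenvalue of a finite tree. Set $\varepsilon=e^{-L^{14}}$.

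\begin{prop}[Stability]\label{pr:stab}
For every small typical $E>0$, there is a coupling of $X\sim\EE\,\omega_{\Gamma_o}$ and $\xi_o$ such that $\EE\,d(X,\xi_o)\le\varepsilon$.
\end{prop}

\begin{proof}
Fix $\eta>0$, and attach independent standard Cauchy variables $Z_v$ to the vertices. Define
\[
X_v^0=\xi_v,\qquad X_v^{j+1}=-\Big(E+\eta Z_v+\sum_{u\in\partial v}X_u^j\Big)^{-1}.
\]
Given $T$, the law of $X_o^j$ is $\omega_\zeta$, where $\zeta$ is obtained by running \eqref{rec} at $z=E+i\eta$ from the real values $\xi_v$ at depth $j$. This $\zeta$ is the Green function of a truncated tree with a real boundary potential. By essential self-adjointness, it converges to $\Gamma_o(E+i\eta)$ as $j\to\infty$. It therefore suffices to prove that, for all small $\eta$,
\begin{equation}\label{ind}
\EE\,d(X_o^j,\xi_o)\le\varepsilon\qquad\text{for all }j.
\end{equation}
We argue by induction, assuming \eqref{ind} for all indices $i<j$.

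For a bounded pseudo-metric $\rho$ on the circle, let $e_i(\rho)=\EE\rho(X_o^i,\xi_o)$, and let $\rho[t]$ be the supremum of $\rho(x,x')$ over $d(x,x')\le t$. We pass from $X_o^{i+1}$ to $\xi_o$ in three stages. First remove the noise at the root. Then replace the values $X_u^i$ of the children by $\xi_u$, one at a time and in a uniformly random order. Finally apply the cutoff at the root. The triangle inequality and the many-to-one formula give
\begin{equation}\label{hybrid}
e_{i+1}(\rho)\le\rho[\sqrt\eta]+\big(\sqrt\eta+\PP(o\text{ is not tame})\big)\|\rho\|_\infty+c\,\EE\rho\big(g_{S_i}X_o^i,\,g_{S_i}\xi_o\big).
\end{equation}
Here $S_i$ is independent of $(X_o^i,\xi_o)$. It equals $E$ plus a sum over a Poisson family of siblings $u$, each contributing either $X_u^i$ or $\xi_u$.

Let $\mathcal G_i$ be the event that this family satisfies $\sum_u|X_u^i-\xi_u|\le\delta$ and $|E+\sum_u\xi_u|\le E^{-2}$. Since $|\xi_u|\le1/E$, we have
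\begin{equation}\label{metric}
\min(1,|x-\xi_u|)\le CE^{-2}d(x,\xi_u).
\end{equation}
The induction hypothesis thus gives $\PP(\mathcal G_i^c)\le\varepsilon/\delta^2\le\delta$. In particular the law of $S_i$ is admissible. With $\delta'=e^{-L^{13}}$, it also gives $\PP(|X_o^i-\xi_o|>\delta')\le\varepsilon/\delta'^2$.

Now use that $d(g_Sx,g_Sx')\le|x-x'|$ however large $S$ is. By independence, the event $\mathcal G_i^c$ contributes to the last term of \eqref{hybrid} at most
\begin{equation}\label{second}
\frac{c\varepsilon}{\delta^2}\Big(\rho[\delta']+\frac{\varepsilon}{\delta'^2}\|\rho\|_\infty\Big).
\end{equation}

Define pseudo-metrics by $\rho_0=d$ and
\[
\rho_{m+1}(x,x')=c\,\EE\big[\rho_m(g_{S_i}x,g_{S_i}x');\mathcal G_i\big],\qquad i=j-1-m.
\]
On $\mathcal G_i$ we have $\|g_{S_i}\|\le E^{-3}$. The bound $g'\le\|g\|^2$, together with Lemma \ref{lm:dist} and Proposition \ref{pr:radius}, gives
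\[
\rho_m[t]\le E^{-7m}t,\qquad\|\rho_m\|_\infty\le C(1+mL)\,c^{n_0}2^{-\lfloor m/n_0\rfloor}.
\]
Hence $\sum_m\|\rho_m\|_\infty\le e^{L^5}$. Using the first bound for $m\le L^{11}$ and the second beyond, we also get $\sum_m\rho_m[\delta']\le\delta^3$. Finally, $\sum_m\rho_m[\sqrt\eta]\to0$ as $\eta\to0$, uniformly in $j$.

Iterate \eqref{hybrid}, using \eqref{second} and $e_0=0$:
\[
e_j(d)\le e^{L^5}\Big(\PP(o\text{ is not tame})+\frac{c\varepsilon^2}{(\delta\delta')^2}\Big)+c\varepsilon\delta+o_{\eta\to0}(1).
\]
For small $E$, the terms not involving $\eta$ add up to less than $\varepsilon/2$. This proves \eqref{ind} for all small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Let $E>0$ be small and typical. By Proposition \ref{pr:stab} and \eqref{metric}, the law $p$ in Lemma \ref{lm:crit} is admissible. Proposition \ref{pr:radius} and Lemma \ref{lm:crit} show that $\Gamma_o(E+i0)$ is almost surely real. The measure $\mu_{(T,o)}$ is symmetric, so the same holds for $-E$.

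By Fubini's theorem, $\mu_{(T,o)}$ is almost surely singular on some fixed interval $(-E_0,E_0)$. Since $T$ is unimodular, what holds almost surely at the root holds almost surely at every vertex \cite{AlLy}.
\end{proof}

\subsection{Proof of Theorem \ref{th:sharp}}

We follow the resonance principle of Aizenman and Warzel \cite{AW}. The regularity that they obtain from the potential is supplied here by the following consequence of Li's Fourier decay theorem \cite{Li}.

\begin{quote}
Let a probability measure on $\mathrm{SL}_2(\R)$ have Zariski-dense support and satisfy $\EE\|g\|^a<\infty$ for some $a>0$. Let $\nu$ be its stationary measure on $\R\cup\{\infty\}$. Then there is $b>0$ such that $\int e^{ikx}\varphi(x)\,\nu(\dd x)=O(|k|^{-b})$ for every $\varphi\in C_c^\infty(\R)$.
\end{quote}

Let $W_n(z)=g_{\Sigma_1}\cdots g_{\Sigma_n}$, where the $\Sigma_j$ are independent copies of $z+\sum_{u\in\partial o}\Gamma_u(z)$. For typical $E$, let $W_n=W_n(E+i0)$. These matrices may be complex.

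\begin{prop}[Resonances]\label{pr:res}
Let $E$ be typical with $0<|E|\le1/2$, and suppose that $\Gamma_o(E+i0)$ is almost surely real. Then $c^n\EE\|hW_nh^{-1}\|^{-1}\le1$ for all $n$ and all invertible real matrices $h$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $E$.

\emph{Step 1: a flux bound.} Let $\im z>0$ and $t(\zeta)=\im\zeta/(1+|\zeta|^2)$. By \eqref{rec},
\[
\im\Gamma_o\ge\sum_{|v|=n}\im\Gamma_v\prod_{j<n}|\Gamma_{v_j}|^2.
\]
Let $W_v$ be the product of the matrices $g_\Sigma$ along the path to $v$, each built from the side children. It sends $(\Gamma_v,1)$ to $\pm(\Gamma_o,1)/\prod_{j<n}\Gamma_{v_j}$. Hence $t(\Gamma_o)\ge\sum_{|v|=n}\|W_v\|^{-2}t(\Gamma_v)$. Take expectations, divide by $\EE t(\Gamma_o)>0$, and let $z\to E$. This gives
\begin{equation}\label{flux}
c^n\EE\|W_n\|^{-2}\le1.
\end{equation}

\emph{Step 2: regularity.} Let $\nu$ be the law of $\Gamma_o$ given that $T$ is infinite. Singling out the first child with an infinite subtree shows that $\nu$ is stationary for a random matrix $g_S$ with $\EE\|g_S\|^{1/2}<\infty$. The variable $S$ is not constant, since a leaf can be added. For $S\ne S'$, the matrices $g_S^{-1}g_{S'}$ and $g_{S'}g_S^{-1}$ are non-trivial upper and lower unipotents. So the support is Zariski dense.

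By Li's theorem, a high convolution power of $\nu$ dominates a multiple of Lebesgue measure on some interval. Higher powers do so on arbitrarily long intervals. Finite subtrees provide the values $-1/E$ and $E/(1-E^2)$, which have opposite signs. Consequently the law of $\Sigma_1$ dominates a multiple of Lebesgue measure on every compact set.

The map $(S,S',S'')\mapsto g_Sg_{S'}g_{S''}$ is a diffeomorphism from $\{S'\ne0\}$ onto the set of matrices in $\mathrm{SL}_2(\R)$ with non-zero upper-left entry. This set is open and has full Haar measure. So the law of $W_6$ dominates a multiple of Haar measure on $\{\|g\|\le2\}$.

\emph{Step 3: matching two paths.} Let $V,V'\in\mathrm{SL}_2(\R)$ have norms $a,b$, say with $a\ge b$. Let $\mathsf r$ be a uniform rotation. With probability at least $1/(Cb^2)$, it aligns the expanded direction of $V'$ with the contracted direction of $V$ up to an angle $b^{-2}$. In that case $\|V\mathsf rV'\|\le Ca/b$. Hence $\EE\|V\mathsf rV'\|^{-2}\ge1/(Ca^2)$.

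The set $\{\|g\|\le2\}$ is invariant under rotations. Applying \eqref{flux} to $W_{2n+6}$ and using Step 2, we therefore get
\[
c^{2n}\,\PP(\|W_n\|\le x)^2\le Cx^2\qquad(x\ge1).
\]
It follows that
\[
c^n\EE\|W_n\|^{-1}=c^n\int_1^\infty\PP(\|W_n\|\le x)\,\frac{\dd x}{x^2}\le C\int_1^{c^n}\frac{\dd x}{x}+1=O(n).
\]
The sequence $c^n\EE\|hW_nh^{-1}\|^{-1}$ is thus $O(n)$. It is also supermultiplicative, so it never exceeds $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
The continued fraction recursion bounds the off-diagonal entries of $M_n$ by $Y_n\sum r_j$ and $Y_n\sum s_j$. Since $\det M_n=1$, it follows that
\[
\|M_n\|\le C\Big(1+\sum r_j\Big)\Big(1+\sum s_j\Big)Y_n.
\]
By Lemma \ref{lm:cert}, $\PP(\sum(r_j+s_j)>n^2)$ decays faster than any exponential. Since $\chi_n\ge\Lambda(c)^n$, formula \eqref{chi} lets us fix $n$ such that
\begin{equation}\label{big}
(c^2q)^n\EE\|M_n\|^{-1}>1.
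\end{equation}

Now let $E$ be uniform on $[-\epsilon,\epsilon]$, and let $\epsilon\to0$. If $\sigma$ is a finite measure with no atom at zero, then
\[
\int\frac{\lambda}{\lambda-E-i0}\,\sigma(\dd\lambda)\longrightarrow\sigma(\R)\qquad\text{in probability}.
\]
Indeed, dominated convergence handles $|\lambda|>2\epsilon$. The rest is the Cauchy transform of a measure of total variation $o(\epsilon)$, so the weak-type inequality handles it.

Apply this to $\mu_{(T,o)}$ with its atom at zero removed, and, on type $-$, to $\lambda^{-2}\mu_{(T,o)}(\dd\lambda)$. Using the symmetry of $\mu_{(T,o)}$ in the second case, we obtain in probability
\[
E\,\Gamma_o\to-\alpha_o,\qquad\Gamma_o/E\to\beta_o\quad\text{on type }-.
\]

With probability $q^n$, none of the families defining $\Sigma_2,\Sigma_4,\dots,\Sigma_{2n}$ has a member of type $+$. On this event $E\Sigma_{2j-1}\to-s_j$ and $\Sigma_{2j}/E\to r_j$. With $h=\mathrm{diag}(1,E)$, direct multiplication then gives $hW_{2n}h^{-1}\to(-1)^nM_n$. By \eqref{big}, we have $c^{2n}\EE\|hW_{2n}h^{-1}\|^{-1}>1$ for a proportion $1-o(1)$ of the energies in $[-\epsilon,\epsilon]$.

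By Proposition \ref{pr:res}, the set $\mathcal S$ of typical energies at which $\PP(\im\Gamma_o>0)>0$ has density $1$ at zero. By \eqref{rec}, $\PP(\im\Gamma_o=0)$ is a fixed point of $x\mapsto e^{c(x-1)}$. On $\mathcal S$ it must therefore equal $q_\dagger$. Finite trees have real boundary values, so $\im\Gamma_o>0$ almost surely on survival. Fubini's theorem completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:loc}}

Let $\alpha^0,\alpha^1,\dots$ be independent copies of $1/r$, and let $N$ be Poisson$(w)$. We may take $s=\alpha^1+\dots+\alpha^N$.

\begin{proof}[Proof of the upper bound]
By exchangeability,
\[
\Lambda(c)\le\chi_1=c^2q\,\EE\frac{\alpha^0}{\alpha^0+\dots+\alpha^N}=c^2q\,\EE\frac1{N+1}=c(1-q).
\]
In terms of $w$, we have $c=we^w$ and $c(1-q)=w(e^w-1)$, and both are increasing. At $w=0.805$, the first exceeds $1.8$ and the second is less than $1$.
\end{proof}

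\begin{proof}[Proof of the lower bound]
Let $\alpha,\alpha'$ be two further independent copies of $1/r$. Define $u_0=\EE[1/(s+\alpha+\alpha')]$ and, for $n\ge1$,
\[
u_n=(c^2q)^n\,\EE\big[1/K(s_0+\alpha,r_1,s_1,\dots,r_n,s_n+\alpha')\big].
\]
The continuant is at least $\alpha K(r_1,s_1,\dots,r_n,s_n)$, so $u_n\le\chi_n\EE r$.

We claim that $(u_n)$ is log-convex. Split the continuant at an entry $x$ with $j$ entries on its left and $j'$ on its right. It factors as $K_{\rm left}K_{\rm right}(x+x_{\rm left}+x_{\rm right})$, where $x_{\rm left}$ and $x_{\rm right}$ are the continued fractions of the two arms. An empty arm has $K=1$, and its value is $\alpha$ or $\alpha'$. Hence, for $j+j'=2n$,
\[
u_n=(c^2q)^n\int_0^\infty\EE[e^{-tx}]\,\phi_j(t)\phi_{j'}(t)\,\dd t,\qquad\phi_j(t)=\EE\big[e^{-tx_{\rm left}}/K_{\rm left}\big].
\]
The law of $x$ depends only on the parity of $j$. Cauchy--Schwarz with $j=n-1$ and $j'=n+1$ gives $u_n^2\le u_{n-1}u_{n+1}$. It follows that $\Lambda(c)\ge u_1/u_0$, and it suffices to show that $u_1>u_0$.

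Let $\beta=1/s$, and let $(N',\beta')$ be an independent copy of $(N,\beta)$. We use the Poisson identities
\[
w\,\EE F\big(1/(s+\alpha)\big)=\EE[NF(\beta)],\qquad c\,\EE\big[\beta F(r+\beta);N\ge1\big]=\EE[(r-1)F(r)].
\]
The first one gives
\[
w^2u_1=c^2q\,\EE\Big[NN'\frac{\beta\beta'}{r+\beta+\beta'};\ N,N'\ge1\Big].
\]
Bound $NN'$ below by $N'+(N-1)$, and apply the second identity to each of the two terms. With
\[
V=\frac{(r-1)\beta}{r+\beta}=\frac{1-\alpha^0}{\alpha^0+\dots+\alpha^N},\qquad\alpha^0=1/r,
\]
we obtain $w^2u_1\ge w\EE[NV]+w\EE[(N-1)_+V]$. By the first identity and exchangeability,
\[
w\EE[NV]=w^2u_0-w^2\EE\frac1{N+2}=w^2u_0-\EE(N-1)_+.
\]
So $u_1>u_0$ as soon as
\begin{equation}\label{goal}
w\,\EE[(N-1)_+V]>\EE(N-1)_+.
\end{equation}

Let $j_m=\EE[V\mid N=m-1]=\EE\big[(\alpha^1+\dots+\alpha^m)^{-1}-1/m\big]$, and note that the integrand is non-negative. As $c\uparrow e$, we have $w\to1$ and $\EE(N-1)_+\to1/e$. Keeping only $N=2$ and $N=3$, we see that \eqref{goal} holds near $e$ provided that $\liminf(j_3/2+j_4/3)>1$.

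A vertex of type $+$ has $\alpha=1$ exactly when it is a leaf. This has conditional probability $e^{-c}/q\to e^{1-e}\in(0.179,0.18)$. Also $\EE\alpha=\mu_c(\{0\})/q\to3-e$. Therefore
\[
\EE[\alpha\mid\alpha<1]\longrightarrow\frac{3-e-e^{1-e}}{1-e^{1-e}}=0.1247\ldots<\frac18.
\]
Keep the cases in which none or exactly one of the $\alpha^i$ equals $1$, and apply Jensen's inequality in each case. For $c$ close to $e$, this gives
\begin{align*}
j_3&\ge0.82^3\cdot\tfrac73+3\cdot0.179\cdot0.82^2\cdot\tfrac7{15}>1.45,\\
j_4&\ge0.82^4\cdot\tfrac74+4\cdot0.179\cdot0.82^3\cdot\tfrac{21}{44}>0.97.
\end{align*}
Thus $j_3/2+j_4/3>1.04$, which completes the proof.
\end{proof}

\begin{thebibliography}{BSV17}

\bibitem[ATA73]{ATA} R.~Abou-Chacra, D.~J. Thouless and P.~W. Anderson. A selfconsistent theory of localization. \emph{J. Phys. C} 6, 1973.

\bibitem[AL25]{AL} A.~Aggarwal and P.~Lopatto. Mobility edge for the Anderson model on the Bethe lattice. arXiv:2503.08949.

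\bibitem[AW13]{AW} M.~Aizenman and S.~Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15, 2013.

\bibitem[AL07]{AlLy} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 2007.

\bibitem[AB23]{AB} A.~Arras and C.~Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403, 2023.

\bibitem[BG01]{BG} M.~Bauer and O.~Golinelli. Exactly solvable model with two conductor-insulator transitions driven by impurities. \emph{Phys. Rev. Lett.} 86, 2001.

\bibitem[BO26]{BO} S.~Becker and I.~Oltman. Quantum percolation conjecture on regular trees. arXiv:2609.38017.

\bibitem[Bor15]{Bor} C.~Bordenave. On quantum percolation in finite regular graphs. \emph{Ann. Henri Poincar\'e} 16, 2015.

\bibitem[BLS11]{BLS} C.~Bordenave, M.~Lelarge and J.~Salez. The rank of diluted random graphs. \emph{Ann. Probab.} 39, 2011.

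\bibitem[BSV17]{BSV} C.~Bordenave, A.~Sen and B.~Vir\'ag. Mean quantum percolation. \emph{J. Eur. Math. Soc.} 19, 2017.

\bibitem[CS21]{CS} S.~Coste and J.~Salez. Emergence of extended states at zero in the spectrum of sparse random graphs. \emph{Ann. Probab.} 49, 2021. arXiv:1809.07587.

\bibitem[KS81]{KS} R.~Karp and M.~Sipser. Maximum matchings in sparse random graphs. \emph{Proc. 22nd FOCS}, 1981.

\bibitem[Kel12]{Kel} M.~Keller. Absolutely continuous spectrum for multi-type Galton Watson trees. \emph{Ann. Henri Poincar\'e} 13, 2012.

\bibitem[Li22]{Li} J.~Li. Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55, 2022.

\bibitem[Llo69]{Llo} P.~Lloyd. Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states. \emph{J. Phys. C} 2, 1969.

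\bibitem[Sha00]{Sha} Y.~Shalom. Explicit Kazhdan constants for representations of semisimple and arithmetic groups. \emph{Ann. Inst. Fourier} 50, 2000.

\bibitem[SVW98]{SVW} C.~Shubin, R.~Vakilian and T.~Wolff. Some harmonic analysis questions suggested by Anderson--Bernoulli models. \emph{Geom. Funct. Anal.} 8, 1998.

\end{thebibliography}
\end{document}
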